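\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{teol}{Theorem}
\newtheorem{pro}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Ad}{\mathrm{Ad}}

\begin{document}

\title[]{Fatou sets and measurably isometric actions of groups of diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Abstract}
We prove that a group of automorphisms of a K3 surface, or of any compact K\"ahler manifold
with vanishing first Chern class, has empty Fatou set unless it is virtually abelian.
This follows from a rigidity theorem: a real analytic action of a dense subgroup of a compact
semisimple Lie group on a closed manifold extends to the whole Lie group as soon as it does so
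measurably for an absolutely continuous invariant probability. The same holds for smooth volume
preserving actions.

\section{Introduction}
A group of diffeomorphisms can resemble a group of isometries without being one. It may be
equicontinuous on a proper open set only, or isometric only after a measurable change of
coordinates. This paper is about algebraic obstructions to such behavior.
For a single map both phenomena occur, as shown by the Siegel discs on K3 surfaces
\cite[McMullen]{McM} and by the non-standard realizations of rotations
\cite[Anosov-Katok]{AK} \cite[Banerjee]{Ban}. For large groups they come up in the dynamics on
projective surfaces \cite[Cantat-Dujardin]{CD1,CD2}, on character varieties
\cite[Rebelo-Roeder]{RR}, and in the study of Kazhdan groups \cite[Zimmer]{Zim}
\cite[Furman-Monod]{FuMo}.

We settle the problem of whether a non-virtually abelian group of automorphisms of a K3
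surface can have a non-empty Fatou set. The answer is negative, and the dimension plays no role.

\begin{teol}
\label{teo:fatou}
Let $X$ be a compact connected complex manifold and let $G$ be a subgroup of $\Aut(X)$.
Assume one of the following:
\begin{enumerate}
\item $G$ has a rotation domain.
\item $G$ preserves a continuous volume form and its Fatou set is not empty.
\end{enumerate}
Then $G$ has a finite index subgroup whose derived group lies in a compact connected semisimple
(possibly trivial) subgroup of $\Aut(X)$.
In particular, if $X$ is K\"ahler and $c_1(X)=0$, every non-virtually abelian subgroup of
$\Aut(X)$ has empty Fatou set.
\end{teol}

The \emph{Fatou set} consists of the points having a neighborhood on which $G$ is
equicontinuous. A \emph{rotation domain} is a non-empty connected invariant open set $U$ such that
the restriction of $G$ to $U$ is relatively compact in $\Aut(U)$.
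The conclusion implies that $G$ acts on the cohomology of $X$ through a virtually abelian group.
So a non-elementary group of automorphisms of a compact K\"ahler surface, rational or not, never
has a rotation domain.

For K3 surfaces the Fatou set was known to be empty when $G$ contains a parabolic element, since
such an element twists the fibers of a genus one fibration. This is the setting in which Cantat
and Dujardin describe invariant measures and orbit closures (cf. \cite{CD1,CD2}). To our knowledge
the case without parabolic elements was open. McMullen's examples show that virtually abelian
groups have to be excluded.

Theorem \ref{teo:fatou} comes from a result that involves no complex structure.
Let $\Lambda$ be a dense subgroup of a compact group $L$. We call a measure preserving action of
$\Lambda$ on a probability space $(M,m)$ \emph{continuous in measure} if, for every measurable set
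$A$, we have $m(\lambda A \,\triangle\, A)\to 0$ when $\lambda\to 1$.
This says that the action extends to $L$ in the measurable category.

\begin{teol}
\label{teo:main}
Let $\Lambda$ be a dense subgroup of a compact connected semisimple Lie group $L$.
Let $M$ be a closed connected manifold of class $C^{\kappa}$, where $\kappa\in\{\infty,\omega\}$.
Let $\rho:\Lambda\to\mathrm{Diff}^{\kappa}(M)$ be an action that preserves an absolutely continuous
probability $m$ and is continuous in measure. If $\kappa=\infty$, assume that $m$ has full support.
Then $\rho$ extends to a $C^{\kappa}$ action of $L$ on $M$. In particular it preserves a
$C^{\kappa}$ Riemannian metric.
\end{teol}

\begin{cor}
\label{cor:std}
Let $\Lambda$, $L$ and $M$ be as above. If a volume preserving $C^{\kappa}$ action of $\Lambda$ on $M$
is measurably conjugate to the action by translations on a homogeneous space $L/H$, then the two
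actions are $C^{\kappa}$ conjugate.
\end{cor}

Thus the non-standard realizations of Anosov and Katok have no semisimple counterpart.
The question of promoting a measurably isometric action to an isometric one goes back to Zimmer
\cite{Zim} (cf. \cite{Fis}). The results we know in this direction rely on property (T)
\cite{FiMa,RHW} or assume that the action is close to an isometric one \cite{DK,DeW}.
Theorem \ref{teo:main} is global and needs no spectral gap. For instance, it applies to every
dense free subgroup of $L$. It says nothing about compact models that are not Lie groups.

The condition on the support cannot be dropped for $\kappa=\infty$. Let a dense free subgroup of
$\mathrm{SO}(3)$ act by rotations on a ball of ${\mathbb S}^{3}$, and extend its generators so that they are
the identity outside a larger ball. This action does not extend to $\mathrm{SO}(3)$.

\subsection{Limits of commutators}
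Our starting point is the method with which Rib\'on \cite{Rib} produces recurrent orbits for groups
of germs. He finds a non-pseudo-solvable subgroup, for instance a free one, whose generators are
close to the identity on a rescaled ball. The iterated commutators of these generators are then
non-trivial and tend to the identity \emph{on a fixed ball}. This version of the Zassenhaus lemma
originates in the work of Ghys \cite{Ghy} and Loray and Rebelo \cite{LR}
(cf. \cite{ER} for finite differentiability on the circle). Rebelo and Roeder use it to study Fatou
sets on cubic surfaces \cite{RR}.

In \cite{Rib} the ball is centered at a fixed point. We have none, so we use a typical point of an
invariant measure whose Lyapunov exponents vanish. The free generators are found by the pigeonhole
principle, playing exponential growth of the group against subexponential growth of derivatives,
as in \cite{HKR}.

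Next we choose the commutators so that their images in $L$ occur at every scale and in every
direction, following the Solovay-Kitaev algorithm \cite{Kit}. Their infinite products converge on a
fixed ball and give a local action of $L$. The size of a commutator in $L$ may be far smaller than
its size as a map, but we never need to compare the two.

Finally, the boundary of the largest open set on which $L$ acts also carries an invariant measure
with vanishing exponents. The construction applies there as well, so this boundary is empty.

\section{Preliminaries and notations}
In Sections 2, 3 and 4, $L$ is a non-trivial compact connected semisimple Lie group, $\Lambda$ is a
countable dense subgroup, and $\rho$ is any $C^{\kappa}$ action of $\Lambda$ on a closed connected
manifold $M$ of dimension $n$. We write $\lambda x$ for $\rho(\lambda)(x)$ and
$[g,h]=ghg^{-1}h^{-1}$.

\subsection{Compact groups}
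We embed $L$ in a unitary group. The operator norm satisfies
\begin{equation}
\label{equ:unit}
\|gh-1\|\le\|g-1\|+\|h-1\|,\qquad \|[g,h]-1\|\le 2\|g-1\|\,\|h-1\| .
\end{equation}
Let ${\mathfrak l}={\mathfrak l}_1\oplus\dots\oplus{\mathfrak l}_s$ be the decomposition of the Lie algebra
of $L$ into simple ideals. For $J\subset\{1,\dots,s\}$ let $L_J$ be the closed connected normal
subgroup with Lie algebra $\oplus_{i\in J}{\mathfrak l}_i$, and put $L_i=L_{\{i\}}$. Near $1$ the group $L$ is
the direct product of the $L_i$. Let $\pi_i$ be the projection of $L$ onto the adjoint group of
${\mathfrak l}_i$. Its restriction to $L_i$ is a local isomorphism.

\subsection{Maps close to the identity}
If $\kappa=\infty$, let $B_r$ be the open ball of center $0$ and radius $r$ in ${\mathbb R}^n$, and let
${\mathcal C}_r$ be the space of smooth maps $B_r\to{\mathbb R}^n$. If $\kappa=\omega$, let $B_r$ be the ball in
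${\mathbb C}^n$, and let ${\mathcal C}_r$ be the space of holomorphic maps $B_r\to{\mathbb C}^n$.
In both cases ${\mathcal C}_r$ is a Fr\'echet space for the convergence of all derivatives on compact sets.
We regard holomorphic maps as smooth maps of ${\mathbb R}^{2n}$, so the same estimates serve both cases.

We denote by $|F|_q$ the $C^q$ norm of $F-Id$. In the following inequalities the radii lie in
$[1/4,4]$. The norm of a composition is taken on a smaller ball, whose successive images stay in
the ball where the factors are measured.
\begin{align}
|F|_q&\le C_q\,|F|_0^{1/2}\,|F|_{2q}^{1/2}, \label{equ:int}\\
|F_1\circ\dots\circ F_N|_q&\le C_{q,N}\max_l|F_l|_q\quad\text{if }\max_l|F_l|_1\le1, \label{equ:tame}\\
|F_1\circ\dots\circ F_N|_q&\le C_q\sum_l|F_l|_q\quad\text{if }\sum_l|F_l|_q\le 1/C_q, \label{equ:sum}\\
|[F,H]|_0&\le C\,(|F|_1|H|_0+|F|_0|H|_1). \label{equ:com}
\end{align}
The first two are the usual interpolation and composition inequalities \cite[Appendix A]{Hor}.
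The third follows by induction from $|F\circ P|_q\le|P|_q+C_q|F|_q$, valid for $|P|_q\le1$.
For the last one, write $F=Id+u$ and $H=Id+v$. Then
$F\circ H-H\circ F=(u\circ H-u)-(v\circ F-v)$, and we compose with $(H\circ F)^{-1}$.

\begin{rem}
\label{rem:prod}
Suppose $|F_k|_q\le c_{k,q}$ on $B_{1/2}$, where $\sum_k c_{k,q}<\infty$ for every $q$. By
(\ref{equ:sum}), for $k_0$ large the maps $F_{k_0}\circ\dots\circ F_k$ converge in ${\mathcal C}_{1/4}$ when
$k\to\infty$. The limit tends to $Id$ when $k_0\to\infty$, at a rate that depends only on the $c_{k,q}$.
\end{rem}

\subsection{Limit elements}
Fix $y\in M$ and a $C^{\kappa}$ chart centered at $y$. We keep track of convergence in $L$ and near
$y$ at the same time.

\begin{defi}
Consider the pairs $(\lambda,\rho(\lambda))$ such that $\rho(\lambda)$, read in the chart, belongs to
${\mathcal C}_r$. For $\kappa=\omega$ this means that it extends holomorphically to $B_r$. Let ${\mathcal G}_r$ be the
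closure of the set of such pairs in $L\times{\mathcal C}_r$. We call $f=(g,F)\in{\mathcal G}_r$ a
\emph{limit element}, and we write $\bar f=g$.
\end{defi}

Limit elements whose second components are close to $Id$ can be multiplied and inverted
componentwise. The result is a limit element on a slightly smaller ball, because the same
operations can be performed on the approximating pairs.

\begin{defi}
A sequence or family of limit elements is \emph{null at $y$} if, for some $r>0$, it eventually lies
in ${\mathcal G}_r$ and converges there to $(1,Id)$.
\end{defi}

\begin{rem}
\label{rem:null}
This notion does not depend on the chart. Termwise products and inverses of null sequences are null.
Suppose that a family is null in ${\mathcal G}_r$, and that $t\in\Lambda$ satisfies $t^{-1}y\in B_r$. Then the
family obtained by conjugating with $(t,\rho(t))$ is also null at $y$.
\end{rem}

\subsection{Neutral measures}
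Given $a,b\in\Lambda$, the associated random walk is $w_\ell=s_\ell\cdots s_1$, where the $s_j$ are
chosen independently and uniformly among $a,a^{-1},b,b^{-1}$.

\begin{defi}
A $\Lambda$-invariant probability $\nu$ on $M$ is \emph{neutral} if for all $a,b\in\Lambda$ and
$\nu$-almost every $x$ we have, almost surely,
\[ \lim_{\ell\to\infty}\frac1\ell\log\|(D_x\rho(w_\ell))^{\pm1}\|=0 . \]
In other words, all the Lyapunov exponents of these random walks vanish.
\end{defi}

\section{Iterated commutators}
The goal of this section is to construct null sequences at typical points of a neutral measure.
We begin with the form of the Zassenhaus lemma that we need (compare \cite[Proposition 3.1]{Rib}).

\begin{pro}
\label{pro:zas}
Given $R\ge1$ there is $\epsilon>0$ with the following property. Let ${\mathcal S}_0$ be a finite symmetric set
of limit elements $(g,F)$, defined near $\overline{B_1}$, with $\|g-1\|\le\epsilon$ and $|F|_2\le\epsilon$
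on $B_1$. Let ${\mathcal S}_{j+1}$ be the set of products of at most $R$ commutators of elements of ${\mathcal S}_j$.
Then ${\mathcal S}_j\subset{\mathcal G}_{1/2}$ for all $j$. Moreover, for every $q$ there is $K_q$ such that
\[ \|g-1\|+|F|_q\le K_q\exp(-(5/4)^j)\quad\text{on } B_{1/2} \]
for all $j\ge0$ and $(g,F)\in{\mathcal S}_j$.
\end{pro}
\begin{proof}
All the sets ${\mathcal S}_j$ are symmetric. Put $r_j=1/2+2^{-j-1}$ and $\epsilon_j=\epsilon^{(4/3)^j}$.
Let $C$ be a large constant depending only on $R$ and $n$. We show by induction that every
$(g,F)\in{\mathcal S}_j$ lies in ${\mathcal G}_{r_j}$ and satisfies
\[ \|g-1\|\le\epsilon_j,\qquad |F|_0\le\epsilon_j,\qquad |F|_2\le C^{j}\quad\text{on }B_{r_j}. \]
Assume this for $j$. By (\ref{equ:int}) we have $|F|_1\le C^{j+1}\epsilon_j^{1/2}$.
If $\epsilon$ is small, then for all $j$ this bound is at most $1$ and $5R\epsilon_j<r_j-r_{j+1}$.
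Hence ${\mathcal S}_{j+1}\subset{\mathcal G}_{r_{j+1}}$, and (\ref{equ:tame}) gives the $C^2$ bound.
By (\ref{equ:unit}) and (\ref{equ:com}), the two other quantities are at most $C^{j+2}\epsilon_j^{3/2}$ on
${\mathcal S}_{j+1}$. If $\epsilon$ is small, this is at most $\epsilon_j^{4/3}=\epsilon_{j+1}$ for all $j$.

Now (\ref{equ:tame}) shows that, for each $q$, the norms $|F|_{2q}$ on ${\mathcal S}_j$ grow at most
exponentially in $j$. We conclude by (\ref{equ:int}).
\end{proof}

\begin{pro}
\label{pro:null}
Let $\nu$ be a neutral measure and let $1\le i\le s$. For $\nu$-almost every $y$ there is a sequence
$(f_j)$, null at $y$, with $\pi_i(\bar f_j)\ne1$ for all $j$.
\end{pro}
\begin{proof}
The group $\pi_i(\Lambda)$ is not virtually solvable. By the Tits alternative \cite{Tit} there are
$a,b\in\Lambda$ whose images generate a free group of rank two. So $\langle a,b\rangle$ is free and $\pi_i$
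is injective on it. Let $y$ be a point at which the exponents of the associated walk vanish almost
surely. Fix $\theta>0$ with $(6n+3n^2)\theta<\log(2/\sqrt3)$.

Choose a finite atlas. Assign to each $z\in M$ one of its charts, in such a way that $z$ stays in a
fixed compact subset of the domain, and translate this chart so that it is centered at $z$.
Given a word $w_\ell=s_\ell\cdots s_1$, let $\varphi_j$ be the expression of $\rho(s_j)$ in the charts
centered at $w_{j-1}y$ and $w_jy$. The maps $\varphi_j$ fix $0$. They are defined on a ball of uniform
radius (a complex ball if $\kappa=\omega$), with uniformly bounded $C^2$ norm.
Let $D_j$ be the derivative of $\varphi_j\circ\dots\circ\varphi_1$ at $0$, with $D_0=Id$.

Call the word \emph{slow} if $\|D_j^{\pm1}\|\le e^{\theta\ell}$ for all $j\le\ell$. For large $\ell$ a word is
slow with probability at least $1/2$. By Kesten's theorem \cite{Kes}, $w_\ell$ takes any given value
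with probability at most $(\sqrt3/2)^\ell$. Hence slow words represent at least
$\frac12(2/\sqrt3)^\ell$ distinct elements. We keep one slow word for each of them.

Put $r=e^{-4\theta\ell}$. For a slow word define
\[ \psi_j(v)=r^{-1}D_j^{-1}\varphi_j(rD_{j-1}v),\qquad \Psi=\psi_\ell\circ\dots\circ\psi_1 . \]
Each $\psi_j$ is tangent to the identity at $0$, and its second derivative on $B_4$ is
$O(re^{3\theta\ell})=O(e^{-\theta\ell})$. By (\ref{equ:sum}) we get $|\Psi|_2=O(\ell e^{-\theta\ell})$ on $B_3$.
Moreover
\[ \varphi_\ell\circ\dots\circ\varphi_1(rv)=rD_\ell\Psi(v). \]

We sort the slow words into classes according to:
\begin{itemize}
\item the chart of the atlas assigned to $w_\ell y$;
\item the coordinates $p$ of $w_\ell y$ in this chart, up to $e^{-6\theta\ell}$;
\item the matrix $D_\ell$, up to $e^{-2\theta\ell}$;
\item the element $w_\ell\in L$, up to $1/\ell$.
\end{itemize}
There are $O(\ell^{\dim L}e^{(6n+3n^2)\theta\ell})$ classes. By the choice of $\theta$, some class $E$ has
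exponentially many elements. Take $w,w'\in E$. In the chart centered at $y$ and rescaled by $r$, the
map $\rho(w'^{-1}w)$ equals $\Psi'^{-1}\circ A\circ\Psi$, where
\[ A(v)=D_\ell'^{-1}D_\ell\,v+r^{-1}D_\ell'^{-1}(p-p') . \]
The affine map $A$ is $O(e^{-\theta\ell})$-close to $Id$. Thus, when $\ell\to\infty$, the map
$\rho(w'^{-1}w)$ becomes $C^2$-close to $Id$ on $B_2$ and $w'^{-1}w$ becomes close to $1$, uniformly in
$w,w'\in E$.

An abelian subgroup of $\langle a,b\rangle$ is cyclic, so it has at most $4\ell+1$ elements of length at most
$2\ell$. Therefore, for large $\ell$, two of the elements $w'^{-1}w$ do not commute. Call them $u_0$ and
$v_0$. They generate a free group of rank two. Fix $\ell$ so large that Proposition \ref{pro:zas}, with
$R=1$, applies to $\{u_0^{\pm1},v_0^{\pm1}\}$. Define
$u_{j+1}=[u_j,v_j]$ and $v_{j+1}=[u_j^{-1},v_j^{-1}]$. By induction $u_j$ and $v_j$ do not commute, so
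$\pi_i(u_j)\neq1$. The sequence $f_j=(u_j,\rho(u_j))$ is null at $y$.
\end{proof}

\section{From null sequences to local actions}
In this section we prove that, at a typical point of a neutral measure, all the elements of $L$ close to
$1$ come from limit elements (Proposition \ref{pro:local}).

\subsection{Return times}
We first find enough conjugations that preserve null sequences.
Let ${\mathcal A}\subset\mathrm{End}({\mathfrak l})$ be the linear span of $\Ad(L)$.

\begin{defi}
A point $y$ is \emph{spanning} if for every neighborhood $U$ of $y$ there is a finite set
$T\subset\Lambda$ such that $t^{-1}y\in U$ for all $t\in T$ and $\Ad(T)$ spans ${\mathcal A}$.
\end{defi}

\begin{lem}
\label{lem:span}
Let $\nu$ be a $\Lambda$-invariant probability. Then $\nu$-almost every point is spanning.
\end{lem}
\begin{proof}
Fix $U$ in a countable basis of open sets. Let $V(y)$ be the span of $\{\Ad(t):t^{-1}y\in U\}$.
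The function $V$ is measurable and takes countably many values, and
$V(\lambda y)=\Ad(\lambda)V(y)$. For almost every $y$ the value $V(y)$ is taken on a set of positive
measure. Since $\nu$ is finite and invariant, such a value is fixed by a finite index subgroup of
$\Lambda$. This subgroup is dense because $L$ is connected, so $\Ad(L)V(y)\subset V(y)$.
If moreover $y\in U$, then $V(y)$ contains the identity, and hence $V(y)={\mathcal A}$.
\end{proof}

\subsection{One simple factor}
Fix $i$ and an orthonormal basis $e_1,\dots,e_d$ of ${\mathfrak l}_i$. When $\pi_i(g)$ is close to $1$, put
$X(g)=\log\pi_i(g)\in{\mathfrak l}_i$. Writing $X=X(g)$ and $X'=X(g')$, the Campbell-Hausdorff formula gives
\begin{align}
X(gg')&=X+X'+O(|X||X'|), \label{equ:ch1}\\
X([g,g'])&=[X,X']+O(|X||X'|(|X|+|X'|)). \label{equ:ch2}
\end{align}
Since $[{\mathfrak l}_i,{\mathfrak l}_i]={\mathfrak l}_i$, we can fix $\eta\in(0,1)$ and $C_0$ with the following property.
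Suppose that $|v_\alpha-e_\alpha|$, $|v'_\beta-e_\beta|$ and $|u_{\alpha\beta}-[v_\alpha,v'_\beta]|$ are at most $\eta$
for all $\alpha,\beta$. Then every unit vector is a linear combination of the $v_\alpha$, and also of the
$u_{\alpha\beta}$, with coefficients bounded by $C_0$.

\begin{defi}
Elements $g_1,\dots,g_d$ of $L$ form a \emph{$\delta$-frame} if $|X(g_\alpha)-\delta e_\alpha|\le\eta\delta$ for all
$\alpha$. Limit elements form a $\delta$-frame if their first components do.
\end{defi}

\begin{lem}
\label{lem:frame}
There are $Q,R\ge1$ and $\delta_*>0$ such that the following holds for $\delta,\delta'\le\delta_*$. Given a
$\delta$-frame $(g_\alpha)$ and a $\delta'$-frame $(g'_\beta)$, there is a $Q\delta\delta'$-frame whose members are
products of at most $R$ elements $[g_\alpha,g'_\beta]^{\pm1}$.
\end{lem}
\begin{proof}
Put $u_{\alpha\beta}=X([g_\alpha,g'_\beta])/(\delta\delta')$. If $\delta_*$ is small, (\ref{equ:ch2}) shows that these vectors
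are bounded and that $Qe_\gamma=\sum c_{\alpha\beta}u_{\alpha\beta}$ with $|c_{\alpha\beta}|\le C_0Q$.
Round each $c_{\alpha\beta}$ to a nearest integer $n_{\alpha\beta}$, and let
$h_\gamma=\prod[g_\alpha,g'_\beta]^{n_{\alpha\beta}}$. By (\ref{equ:ch1}),
\[ \left|\frac{X(h_\gamma)}{\delta\delta'}-Qe_\gamma\right|\le C+CQ^2\delta\delta' , \]
where $C$ does not depend on $Q$. Take $Q\ge 2C/\eta$, then $R\ge d^2(C_0Q+1)$, and finally $\delta_*$ small.
\end{proof}

\begin{pro}
\label{pro:sk}
Let $y$ be a spanning point and let $i\in J$. Suppose that $(f_j)$ is null at $y$, with $\bar f_j\in L_J$ and
$\pi_i(\bar f_j)\ne1$ for all $j$. Then there are limit elements $\sigma(g)$, defined for $g\in L_i$ close to $1$,
such that
\[ \overline{\sigma(g)}\in L_J,\qquad \pi_i(\overline{\sigma(g)})=\pi_i(g), \]
and the family $\sigma(g)$ is null at $y$ when $g\to1$.
\end{pro}
\begin{proof}
Since $L_J$ is closed and normal, all the limit elements constructed below have their first
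component in $L_J$.

\emph{A first frame.} Put $\tau_j=|X(\bar f_j)|>0$. Passing to a subsequence, $X(\bar f_j)/\tau_j$ converges to a
unit vector $v$. By Remark \ref{rem:null} there is a finite set $T\subset\Lambda$ such that $\Ad(T)$ spans
${\mathcal A}$ and $(tf_jt^{-1})_j$ is null for each $t\in T$. As ${\mathfrak l}_i$ is simple, the vectors $\Ad(t)v$ span it.
So for some large $N$ there are integers $n_{\alpha,t}$ with
\[ \Big|\sum_{t\in T}n_{\alpha,t}\Ad(t)v-Ne_\alpha\Big|<\eta N\qquad(1\le\alpha\le d). \]
The $d$ sequences $\prod_{t}(tf_jt^{-1})^{n_{\alpha,t}}$ are null. By (\ref{equ:ch1}), their $j$-th terms form an
$N\tau_j$-frame for large $j$.

Rescale the chart so that these sequences converge in ${\mathcal G}_3$. Let $\epsilon$ be given by Proposition
\ref{pro:zas} for the number $R$ of Lemma \ref{lem:frame}. Fixing a large $j$, we get a $\delta$-frame $W_1$ with
$\delta\le\delta_*$ and $u:=Q\delta<1$. We may assume that its members, their inverses, and all products of at most
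$R$ commutators of them satisfy the smallness condition of Proposition \ref{pro:zas}.

\emph{Frames at all scales.} Put $\delta_k=u^k/Q$, so that $\delta_1=\delta$ and $Q\delta_k\delta_l=\delta_{k+l}$.
For $k\ge2$ let $W_k$ be the $\delta_k$-frame that Lemma \ref{lem:frame} produces from
$W_{\lfloor k/2\rfloor}$ and $W_{\lceil k/2\rceil}$. Take ${\mathcal S}_0=W_1^{\pm1}\cup W_2^{\pm1}$. By induction
$W_k\subset{\mathcal S}_p$ whenever $2^p\le k\le2^{p+1}$. Thus Proposition \ref{pro:zas} gives
\begin{equation}
\label{equ:small}
\|g-1\|+|F|_q\le K_q\exp\big(-(5/4)^{\lfloor\log_2k\rfloor}\big)\quad\text{on }B_{1/2}
\end{equation}
for $(g,F)\in W_k^{\pm1}$. The right-hand side is summable in $k$.

\emph{Infinite products.} Let $k$ be large and suppose that $g\in L$ satisfies $|X(g)|\le(d+1)\delta_{k-1}$.
Express $X(g)$ in the basis of ${\mathfrak l}_i$ given by $W_k$ and round the coordinates. These are bounded by
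$C_0(d+1)/u$. We obtain a product $h_k$ of at most $R'$ elements of $W_k^{\pm1}$, with $R'$ independent of $k$
and $g$, such that
\[ |X(\bar h_k^{-1}g)|\le d\,\delta_k+O(\delta_{k-1}^2)\le(d+1)\delta_k . \]
So the step can be repeated with $\bar h_k^{-1}g$ and $k+1$.

Given $g\in L_i\setminus\{1\}$ close to $1$, start from the largest $k_0$ such that
$|X(g)|\le(d+1)\delta_{k_0-1}$. By (\ref{equ:unit}), (\ref{equ:small}) and Remark \ref{rem:prod}, the limit
\[ \sigma(g)=\lim_{k\to\infty}h_{k_0}h_{k_0+1}\cdots h_k \]
exists in ${\mathcal G}_{1/4}$. By construction $\pi_i(\overline{\sigma(g)})=\pi_i(g)$.
Put $\sigma(1)=(1,Id)$. When $g\to1$ we have $k_0\to\infty$, and so $\sigma(g)\to(1,Id)$.
\end{proof}

\subsection{All the factors}
Proposition \ref{pro:sk} prescribes only the $i$-th component of $\overline{\sigma(g)}$. We remove the other
components by taking $J$ minimal.

\begin{pro}
\label{pro:local}
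Let $\nu$ be a neutral measure. For $\nu$-almost every $y$ there are limit elements $(g,F_g)$, defined for all
$g\in L$ close to $1$, that form a null family at $y$ when $g\to1$.
\end{pro}
\begin{proof}
By Lemma \ref{lem:span} we may assume that $y$ is spanning, and that it satisfies Proposition \ref{pro:null} for
every index. Let $I$ be the set of indices $i$ for which a null family $(g,F_g)$ exists for $g\in L_i$ close to $1$.
Since $L$ is locally the product of the $L_i$, it suffices to show that $I=\{1,\dots,s\}$.

Suppose not, and take the null sequence of Proposition \ref{pro:null} for an index outside $I$.
By the definition of $I$, we can multiply it by null sequences that cancel its components in the
$L_i$ with $i\in I$. Hence there are a set $J$ disjoint from $I$ and a null sequence $(f_j)$ with
$\bar f_j\in L_J\setminus\{1\}$ for all $j$. Choose $J$ minimal with this property. After passing to a
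subsequence, there is $i\in J$ with $\pi_i(\bar f_j)\ne1$ for all $j$.

Let $\sigma$ be given by Proposition \ref{pro:sk}, and put $\phi(g)=\overline{\sigma(g)}$. Choose a finite set
$T\subset\Lambda$ such that $\Ad(T)$ spans ${\mathcal A}$ and the families $t\sigma(g)t^{-1}$ are null for $t\in T$.
When $g,h\to1$ in $L_i$, the families
\[ \sigma(gh)^{-1}\sigma(g)\sigma(h)\qquad\text{and}\qquad\sigma(tgt^{-1})^{-1}\,t\sigma(g)t^{-1} \]
are null. Their first components lie in $L_J$, are close to $1$ and are killed by $\pi_i$. So they lie in
$L_{J\setminus\{i\}}$. By the minimality of $J$, they equal $1$ for all $g,h$ close enough to $1$.

Thus $\phi$ is a local homomorphism from $L_i$ to $L$. It is continuous at $1$, hence smooth near $1$.
Its differential $d\phi:{\mathfrak l}_i\to{\mathfrak l}$ commutes with $\Ad(T)$, and therefore with $\Ad(L)$.
The image of $d\phi$ is then a simple ideal that projects onto ${\mathfrak l}_i$, so it is ${\mathfrak l}_i$.
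Since $\pi_i\circ\phi=\pi_i$, we get $\phi(g)=g$ near $1$. This means $i\in I$, a contradiction.
\end{proof}

\section{Global actions}
We now prove the results stated in the introduction. In Sections 5.1 and 5.2 we keep the conventions
of Section 2.

\subsection{The continuity set}
\begin{defi}
The \emph{continuity set} $\Omega$ consists of the points $y\in M$ at which the family
$(\lambda,\rho(\lambda))$ is null when $\lambda\to1$ in $\Lambda$.
\end{defi}

\begin{lem}
\label{lem:omega}
The set $\Omega$ is open and $\Lambda$-invariant. The action of $\Lambda$ on $\Omega$ extends to an action of $L$ by
$C^{\kappa}$ diffeomorphisms, which is continuous for the $C^\infty$ topology on compact subsets.
\end{lem}
\begin{proof}
Openness is clear, and invariance follows by conjugation.
Let $y\in\Omega$, and let $B_r$ be a ball on which $\rho(\lambda)\to Id$ when $\lambda\to1$. Let $\lambda_j\in\Lambda$ converge to
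$g\in L$, and fix $q\ge1$. Write $\lambda_j=\lambda\lambda_j'$, where $\lambda\in\Lambda$ is so close to $g$ that the maps
$\rho(\lambda_j')$ are $C^q$-close to $Id$ on $B_{r/2}$ for large $j$. The identity
\[ \rho(\lambda'_j)=\rho(\lambda'_l)\circ\rho(\lambda_l^{-1}\lambda_j) \]
shows that these maps form a Cauchy sequence for the $C^{q-1}$ norm on $B_{r/4}$. Since $q$ is arbitrary,
$\rho(\lambda_j)$ converges near $y$ in the $C^\infty$ topology. For $\kappa=\omega$ the ball is complex, so the limit is
analytic. The limit sends $y$ into $\lambda(B_r\cap{\mathbb R}^n)\subset\Omega$.

As this holds for every convergent sequence, the limit depends only on $g$, and it does so continuously.
The group law passes to the limit.
\end{proof}

The next condition allows us to identify limit elements with elements of the original action.

\begin{defi}
A point $y$ is \emph{determining} if the following holds. Whenever $\lambda_j\to1$ and $\rho(\lambda_j)$ converges
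pointwise to a $C^{\kappa}$ map on a connected open neighborhood of $y$, this map is the identity.
\end{defi}

\begin{lem}
\label{lem:det}
Let $\nu$ be a neutral measure whose support consists of determining points. Then $\nu(\Omega)=1$.
\end{lem}
\begin{proof}
Take $y\in\mathrm{supp}\,\nu$ as in Proposition \ref{pro:local}, with null family $(g,F_g)\in{\mathcal G}_r$.
Let $\lambda\in\Lambda$ be close to $1$. Then $(\lambda,F_\lambda)$ is a limit of pairs $(\lambda_j,\rho(\lambda_j))$.
We have $\lambda^{-1}\lambda_j\to1$, and $\rho(\lambda^{-1}\lambda_j)$ converges to $\rho(\lambda)^{-1}\circ F_\lambda$ on
$B_r\cap{\mathbb R}^n$. Since $y$ is determining, $\rho(\lambda)=F_\lambda$ there. Thus $y\in\Omega$.
\end{proof}

\subsection{Two sources of neutral measures}
We use the following observation twice. Let $c(\lambda,\xi)$ be a continuous real additive cocycle over an action
on a compact space that preserves a probability. Then $c(a^{-1},\cdot)$ and $c(a,\cdot)$ have opposite integrals.
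So $c$ has mean zero over one step of our symmetric random walks.

\begin{lem}
\label{lem:pesin}
Let $m$ be an absolutely continuous invariant probability for which $\rho$ is continuous in measure.
Then $m$ is neutral.
\end{lem}
\begin{proof}
Fix $a,b\in\Lambda$. Pesin's formula holds for independent random compositions of finitely many $C^2$ diffeomorphisms
with an absolutely continuous stationary probability \cite{LY} \cite[Chapter IV]{LQ}. It says that the integral of the sum of the
positive Lyapunov exponents equals
\[ \sup_{\mathcal P}\ \lim_{\ell\to\infty}\frac1\ell\,{\mathbb E}\,H_m\Big(\bigvee_{j<\ell}w_j^{-1}{\mathcal P}\Big), \]
where ${\mathcal P}$ runs over the finite measurable partitions.

Fix ${\mathcal P}$ and $\epsilon>0$. By continuity in measure, there is an open neighborhood $V$ of $1$ such that
$H_m(\lambda^{-1}{\mathcal P}\mid{\mathcal P})\le\epsilon$ for $\lambda\in V\cap\Lambda$. Choose a finite set $E\subset\Lambda$ with $L=VE$.
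Then each $w\in\Lambda$ satisfies $H_m(w^{-1}{\mathcal P}\mid e^{-1}{\mathcal P})\le\epsilon$ for some $e\in E$. Hence
\[ H_m\Big(\bigvee_{j<\ell}w_j^{-1}{\mathcal P}\Big)\le\#E\cdot H_m({\mathcal P})+\ell\epsilon . \]
So the entropy is zero and no exponent is positive. The integral of the sum of all the exponents is the mean of
the logarithmic Jacobian, which is zero by the observation above. Therefore all the exponents vanish.
\end{proof}

\begin{lem}
\label{lem:bdry}
If $\partial\Omega$ is not empty, it supports a neutral measure.
\end{lem}
\begin{proof}
Let $\hat M$ be the compact bundle of complete flags in $TM$. Take points $y_j\in\Omega$ converging to a point of
$\partial\Omega$, and a flag $\xi_j$ over each $y_j$. By Lemma \ref{lem:omega}, $L$ acts continuously on the part of $\hat M$
over $\Omega$. Let $\hat\nu_j$ be the image of the Haar probability under $g\mapsto g\xi_j$, and let $\hat\nu$ be a weak
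limit of these measures. It is a $\Lambda$-invariant probability on $\hat M$.
Since $L$ is compact, the orbits $Ly_j$ leave every compact subset of $\Omega$. So the projection $\nu$ of $\hat\nu$
is supported on $\partial\Omega$.

Fix $a,b\in\Lambda$ and a Riemannian metric. Over $\hat M$ the derivative cocycle is triangular in orthonormal bases
adapted to the flags. Its Lyapunov exponents are therefore the Birkhoff averages of the logarithms of the moduli
of the diagonal entries. These logarithms are continuous additive cocycles. By the random ergodic theorem, their
averages equal their means over the ergodic components of $\hat\nu$ for $\langle a,b\rangle$.
Each component is invariant, so these means are zero. Hence $\nu$ is neutral.
\end{proof}

\subsection{Extension of the action}
\begin{proof}[Proof of Theorem \ref{teo:main}]
We may assume that $L$ is non-trivial. Suppose first that $\Lambda$ is countable.

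If $\lambda_j\to1$, then $\rho(\lambda_j)\to Id$ in $m$-measure, as one sees by partitioning $M$ into sets of small
diameter. So a pointwise limit of $\rho(\lambda_j)$ on an open set equals $Id$ $m$-almost everywhere on that set.
For $\kappa=\infty$ the measure has full support, and hence every point is determining.
For $\kappa=\omega$, an analytic map on a connected open set that fixes a set of positive Lebesgue measure
pointwise is the identity. Hence the points of $\mathrm{supp}\,m$ are determining. So are the points of
$\overline\Omega$, because $\rho(\lambda_j)\to Id$ on $\Omega$.

By Lemmas \ref{lem:pesin} and \ref{lem:det}, $\Omega$ is not empty. If $\partial\Omega$ were not empty, Lemma
\ref{lem:bdry} would give a neutral measure $\nu$ on it, and Lemma \ref{lem:det} would give $\nu(\Omega)=1$.
This is absurd. As $M$ is connected, $\Omega=M$.

By Lemma \ref{lem:omega}, $\rho$ extends to a continuous action $\bar\rho$ of $L$ by $C^{\kappa}$ diffeomorphisms.
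Such an action of a Lie group is of class $C^{\kappa}$ on $L\times M$ \cite[Section 5.2]{MZ}.
Averaging a $C^{\kappa}$ metric over $L$ gives an invariant one.

For general $\Lambda$, construct $\bar\rho$ from a countable dense subgroup. Given $\lambda\in\Lambda$, take $\lambda_j\to\lambda$
in this subgroup. The maps $\rho(\lambda^{-1}\lambda_j)$ converge to $Id$ in measure and to
$\rho(\lambda)^{-1}\circ\bar\rho(\lambda)$ uniformly. The argument of the second paragraph gives $\rho(\lambda)=\bar\rho(\lambda)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:std}]
Continuity in measure holds on $L/H$ and is preserved by measurable conjugacy. So the action extends to $L$
by Theorem \ref{teo:main}. The volume is ergodic, hence concentrated on one $L$-orbit. This orbit is closed, so it
is all of $M$. By continuity the conjugacy intertwines the two actions of $L$. A measurable isomorphism
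between transitive actions of $L$ agrees almost everywhere with an equivariant bijection, and such a bijection
is a $C^{\kappa}$ diffeomorphism.
\end{proof}

\subsection{Fatou sets}
\begin{proof}[Proof of Theorem \ref{teo:fatou}]
Let $U$ be a rotation domain. The restriction of $G$ to $U$ is injective by the identity principle.
Its closure $K$ is a compact group of diffeomorphisms of a connected manifold. By the theorem of Bochner and
Montgomery, $K$ is a Lie group and acts smoothly \cite[Section 5.2]{MZ}.
Let $K_0$ be its identity component. The group $G_0=G\cap K_0$ has finite index in $G$, and
$\Lambda=[G_0,G_0]$ is dense in the compact connected semisimple group $L=[K_0,K_0]$.

Average over $K$ a smooth probability with compact support in $U$. We get an absolutely continuous invariant
probability on $X$, for which the action of $\Lambda$ is continuous in measure. Theorem \ref{teo:main} with
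$\kappa=\omega$ extends this action to $L$. The elements of $L$ act as uniform limits of holomorphic maps, so they
are holomorphic. This settles Case (1).

In Case (2), let $U$ be a component of the Fatou set. The group $G$ permutes the components and preserves a
finite volume, so the stabilizer $G_1$ of $U$ has finite index. We claim that $U$ is a rotation domain of $G_1$.
Any sequence in $G_1$ has a subsequence $(g_j)$ such that $g_j$ and $g_j^{-1}$ converge locally uniformly
to holomorphic maps $f,h:U\to X$. These maps pull the volume form back to itself, so they are local
biholomorphisms. It follows that, for $z\in U$ and large $j$, the point $f(z)$ belongs to $g_j(U)=U$.
Thus $f(U)\subset U$, and likewise $h(U)\subset U$. Passing to the limit, $f\circ h=h\circ f=Id$.
This proves the claim, and Case (1) applies to $G_1$.

Finally, let $X$ be K\"ahler with $c_1(X)=0$. Then some power $K_X^{\otimes k}$ of the canonical bundle is trivial,
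and the identity component of $\Aut(X)$ is a torus \cite{Bea}. If $\alpha$ trivializes $K_X^{\otimes k}$, every
automorphism multiplies the volume form $|\alpha|^{2/k}$ by a constant. This constant is $1$, since the total volume
is preserved. So Case (2) applies whenever the Fatou set is not empty. A torus has no non-trivial connected
semisimple subgroup, and therefore $G$ is virtually abelian.
\end{proof}

\end{document}
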